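\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\PHP}{PHP}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\E}{E}

\title{The size of small-depth Frege proofs for $\PHP$ at every depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of depth-$d$ Frege refutations of the functional and
onto Pigeon Hole Principle up to a constant factor in the exponent. Both on
the $n\times n$ grid with $n$ odd, and for $n+1$ pigeons and $n$ holes, the
answer is $2^{\Theta(dn^{1/d})}$ for all $1\le d\le\log n$, with constants
that do not depend on $d$. We also give matching bounds on the number of
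lines, with and without a limit on the size of a line. The lower bounds do
not use restrictions that preserve the Pigeon Hole Principle. They come from
a random walk that moves the homeless pigeon, which reduces the problem to
known results about small-depth formulas on the Boolean cube.
\end{abstract}

\section{Introduction}

A Frege refutation starts from a contradictory set of clauses, the axioms,
and applies rules from a fixed finite list until it obtains the constant
false. Its power depends on which formulas may be written along the way. We
allow formulas over $\lor$ and $\neg$ with at most $d$ nested layers of
disjunctions, so that $d=1$ is resolution, and we ask how the cost of a
refutation decreases as $d$ grows.

The standard test for this question is the Pigeon Hole Principle ($\PHP$). We
consider its functional and onto form, whose axioms claim that a bipartite
graph with one more pigeon than holes has a perfect matching. Two graphs are
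of interest: the complete graph $K_{n+1,n}$, and the $n\times n$ grid with
$n$ odd.

\paragraph{Previous work.}
For resolution, Haken \cite{haken} proved the lower bound $2^{\Omega(n)}$ on
the complete graph, and Dantchev and Riis \cite{dr} obtained a bound of the
same form for matchings of a chess board. Ajtai \cite{ajtai} showed that no
constant depth allows polynomial size. Kraj\'{\i}\v{c}ek, Pudl\'ak and Woods
\cite{kpw} and Pitassi, Beame and Impagliazzo \cite{pbi} strengthened this to
$\exp(n^{c^{-d}})$ for a constant $c>1$.

A better dependence on $d$ was first reached for Tseitin formulas, by
Pitassi, Rossman, Servedio and Tan \cite{prst} and by H{\aa}stad
\cite{htseitin}. For Tseitin formulas on the grid, H{\aa}stad and Risse
\cite{hr} proved the bound $\exp(\Omega(n^{1/d}/\log^4 n))$. Pitassi,
Ramakrishnan and Tan \cite{prt} found that much larger bounds hold for the
number of lines when each line is small.

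The work closest to ours is that of H{\aa}stad \cite{hphp}. He proved that
$\PHP$ on the grid needs size $\exp(n^{1/(2d-1)}/(\log n)^{O(1)})$, which is
superpolynomial up to depth of order $\log n/\log\log n$. For $K_{n+1,n}$
this gives the exponent $1/(4d-2)$. He also proved that if lines have size
$M$, then their number is exponential in $n/(\log M)^{O(d)}$. In the other
direction, Buss \cite{buss} gave proofs of polynomial size when the depth is
not restricted, and size $\exp(n^{O(1/d)})$ is possible in depth $d$
\cite{agg}.

\paragraph{Our results.}
We close the gap between these bounds. The following statements hold for
both graphs and for all $1\le d\le\log n$, with constants independent of $d$.
\begin{enumerate}
\item The least size of a depth-$d$ refutation is
\[ 2^{\Theta(d\,n^{1/d})}. \]
\item The least number of lines in a depth-$d$ refutation is
$2^{\Theta(n^{1/d}+\log n)}$.
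\item If lines have size at most $M$, where $M$ exceeds a fixed polynomial in
$n$, then the least number of lines is, up to a factor polynomial in $M$,
\[ \exp\Bigl(2^{\pm O(d)}\cdot\frac{n}{(\frac1d\log M)^{d-1}}\Bigr). \]
\end{enumerate}
The lower bounds are Theorems~\ref{thm:size}, \ref{thm:short}
and~\ref{thm:lines}. They hold in every Frege system, and they remain true if
the functional or the onto axioms are dropped. The upper bounds are
Theorem~\ref{thm:upper}. A change of rules can change the depth by an
additive constant, and so these are stated for one natural system, given in
Section~\ref{sec:frege}.

At $d=\log n$ the size is polynomial, so the first statement covers the
whole range. It is the analogue for proofs of Rossman's tight bound for
formulas computing parity \cite{rossman}. The third statement is still strong
at logarithmic depth. For all $C$ and $\delta>0$ there is a $\gamma>0$ such
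that refutations of depth $\gamma\log n$ with lines of size $n^C$ need
$\exp(n^{1-\delta})$ lines.

\paragraph{Techniques used.}
The earlier bounds for large $d$ apply $d$ restrictions, each of which turns
the contradiction into a smaller copy of itself, and each of which loses
something. We never shrink the instance.

Consider the assignments in which all pigeons but one have a hole. We walk
among them by letting the homeless pigeon take the hole of a random pigeon.
The plan is to call a formula true if it stays true along the walk. The axioms
are true in this sense, since the violation keeps moving away. The work is to
show that, almost everywhere, each formula or its negation is true.

The key lemma says that, outside an exponentially small set of starting
points, a small-depth formula cannot tell one step of the walk from two. The
reason is that two steps amount to exchanging the holes of two pigeons and
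then taking one step. Disjoint exchanges generate a Boolean cube, and there
we can use the optimal switching theorem for formulas of Harsha, Molli and
Shankar \cite{hms}. The lemma applies because our notion of truth for a
formula of depth $d$ is itself computed by a random formula of depth $d$ and
comparable size.

\paragraph{Outline of the paper.}
Section~\ref{sec:prelim} has definitions and the two results that we quote.
Section~\ref{sec:walk} describes the walk and embeds it in the grid. The key
lemma is proved in Section~\ref{sec:two}, and Section~\ref{sec:eval} uses it
to evaluate a proof. The lower bounds follow in Sections~\ref{sec:size}
and~\ref{sec:lines}, and the upper bounds in Section~\ref{sec:upper}.
Section~\ref{sec:final} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two. For $d\ge1$ and $M\ge2^d$ we put
\[ \lambda(d,M)=\Bigl(\frac{\log M}{d}\Bigr)^{d-1}\ge 1 . \]
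We often use that
\begin{equation}\label{eq:lambda}
\lambda(d,M^a)=a^{d-1}\lambda(d,M)\qquad\text{and, for $d\ge2$,}\qquad
\lambda(d-1,M)\log M\le e\,d\,\lambda(d,M).
\end{equation}

\subsection{The formulas to refute}

For a bipartite graph $G$, the formula $\PHP(G)$ has a variable $x_e$ for
each edge $e$. The axioms of a node $v$ are $\bigvee_{e\ni v}x_e$ and the
clauses $\neg x_e\lor\neg x_f$ for distinct edges $e,f$ at $v$. We write
$\PHP_n$ for either of two formulas: the one where $G=K_{n+1,n}$, and the one
where $n$ is odd and $G$ is the $n\times n$ grid. We assume throughout that
$n$ is larger than a suitable constant.

\subsection{Frege proofs}\label{sec:frege}

Formulas are built from variables and the constant $0$ by $\neg$ and binary
$\lor$. A \emph{literal} is a variable, the constant $0$, or the negation of
one of these. The \emph{depth} of a formula is the largest number of maximal
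blocks of consecutive $\lor$'s on a path from the root to a leaf. As in
\cite{hphp}, literals have depth $0$ and clauses have depth $1$. Size is the
number of symbols.

A \emph{Frege system} is a finite set of sound rule schemes. A
\emph{refutation} is a sequence of formulas, called lines, that ends with $0$
and in which each line is an axiom or follows from earlier lines by a rule.
Its size is the total size of the lines and its depth is their largest depth.

The upper bounds use the system $\mathcal F_0$ with the following rules.
\begin{itemize}
\item (Logical axioms) $p\lor\neg p$ and $\neg0$.
\item (Weakening) $r\to r\lor p$.
\item (Rearrangement, with or without the side formula $r$)
$r\lor(p\lor p)\to r\lor p$, \ $r\lor(p\lor q)\to r\lor(q\lor p)$, \ and
$r\lor(p\lor(q\lor s))\leftrightarrow r\lor((p\lor q)\lor s)$.
\item (Negation) $r\lor p\to r\lor\neg\neg p$, \ and \
$r\lor\neg p,\ r\lor\neg q\to r\lor\neg(p\lor q)$.
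\item (Cut) $r\lor p,\ r\lor\neg p\to r$.
\end{itemize}

The \emph{reduced form} of a formula is obtained by erasing all double
negations, which does not increase the depth. A reduced formula is a literal,
a disjunction, or a negated disjunction. Let $\dis(F)$ be the set of maximal
subformulas of a reduced formula $F$ that are not disjunctions. We call them
its \emph{disjuncts}. The \emph{weight} of a reduced formula is given by
$\|\ell\|=1$ for a literal and by
\[ \|F\|=\|\neg F\|=\sum_{D\in\dis(F)}\|D\| \]
for a disjunction $F$. The weight of any formula is that of its reduced
form. It is at most the size, and it does not increase when we pass to a
subformula.

\subsection{Formulas on the Boolean cube}

An \emph{AND-OR formula} is a tree of AND and OR gates of unbounded fan-in.
Its depth is the largest number of gates on a path and its size is the number
of leaves. A restriction $\rho\sim R_q$ leaves each variable free with
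probability $q$ and otherwise gives it a uniform value, independently. We
write $\DT(g)$ for the decision tree depth of $g$. Let $A$ be a sufficiently
large absolute constant and let $s\ge1$ be an integer. We quote the
multi-switching lemma and the criticality theorem for formulas.

\begin{theorem}[H{\aa}stad \cite{hmulti}]\label{thm:multi}
Let $g_1,\dots,g_S$ be CNFs or DNFs of width $w$ and let $\rho\sim R_q$.
Except with probability $S(Aqw)^s$, there is a decision tree of depth at most
$s$ at each leaf of which every $g_i|_\rho$ has decision tree depth at most
$\lceil\log 2S\rceil$.
\end{theorem}

\begin{theorem}[Harsha, Molli and Shankar \cite{hms}]\label{thm:hms}
Let $g$ be an AND-OR formula over literals, of depth at most $k$ and size at
most $S$, where $k\ge1$ and $S\ge2^k$. For $\rho\sim R_q$,
\[ \Pr[\DT(g|_\rho)\ge s]\le\bigl(qA^k\lambda(k,S)\bigr)^s . \]
\end{theorem}

In \cite{hms} the factor multiplying $q$ is written
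$O(32^{k-1}(\frac{\log S}{k-1}+1)^{k-1})$, which is at most $A^k\lambda(k,S)$
when $S\ge 2^k$. The case $k=1$ is covered by the ordinary switching lemma
\cite{hswitch}.

A \emph{$2$-formula} is an AND-OR formula whose leaves are arbitrary
functions of at most two variables. Such leaves do not cost a level of depth.

\begin{lemma}\label{lem:crit}
There is a constant $A_1$ such that the following holds. Let $g$ be a
$2$-formula of depth at most $k$ and size at most $S$, where $k\ge1$ and
$S\ge2^k$. If $q\le1/(A_1^k\lambda(k,S))$ and $\rho\sim R_q$, then
$\Pr[\DT(g|_\rho)>2s]\le2S2^{-s}$.
\end{lemma}

\begin{proof}
There are at most $S$ maximal subformulas of depth at most one, and each is a
CNF or DNF of width two. Apply Theorem~\ref{thm:multi} to them with
$q_1=1/(4A)$. It fails with probability at most $S2^{-s}$. If $k=1$ there is
only one such subformula, we get depth $s+1\le2s$, and we are done.

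Let $k\ge2$. At a leaf of the common tree, each of these subformulas is both
a CNF and a DNF of size at most $4S\log 4S$. Take the form whose top gate
merges with the gate above it. As that gate has depth at least two, we obtain
a formula over literals of depth at most $k$ and size at most $S^5$. Now apply
a second restriction with $q_2=1/(4A^k\lambda(k,S^5))$. By
Theorem~\ref{thm:hms}, except with probability $2^s4^{-s}$ the formulas at all
leaves get decision trees of depth at most $s$. By (\ref{eq:lambda}) we have
$q\le q_1q_2$ if $A_1$ is large, and restricting further does not increase
decision tree depth.
\end{proof}

\section{Placements}\label{sec:walk}

\subsection{The walk and local models}

Let the pigeons and the holes both be numbered $0,\dots,N$, where hole $0$ is
fictitious. A \emph{placement} is a bijection $\pi$ from pigeons to holes, and
the pigeon $v=\pi^{-1}(0)$ is \emph{homeless}. The \emph{neighbors} of $\pi$
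are the $N$ placements $\pi\circ(v\,a)$ with $a\ne v$. Equivalently they are
the placements $(0\,h)\circ\pi$ with $h\ne0$. This defines an undirected
$N$-regular graph. Placements are the critical assignments of Haken
\cite{haken}, and the same move is used in resolution lower bounds
\cite{haken,bp}.

We always write $\pi'$ for a random neighbor of $\pi$ and $\pi''$ for a random
neighbor of $\pi'$. For a real function $f$ on placements let
$Pf(\pi)=\E f(\pi')$.

A \emph{question} asks either for $\pi(a)$, for a fixed pigeon $a$, or for
$\pi^{-1}(h)$, for a fixed hole $h$. A Boolean function of $\pi$ is
\emph{local} if it is determined by the answers to at most two fixed
questions. A \emph{local formula} is an AND-OR formula whose leaves are local
functions. If $\sigma$ is a fixed permutation and $f$ is local, then so are
$f(\sigma\circ\pi)$ and $f(\pi\circ\sigma)$.

\begin{definition}\label{def:model}
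Suppose that each variable of a CNF is given at most two questions, none of
them about hole $0$, and a Boolean function of the answers. The constant $0$
has no questions. For a literal $\ell$, let $W(\ell)$ be the set of placements
in which $\ell$ is true and no pigeon that it asks about is homeless. This is
a \emph{local model of order $N$} if for every axiom $C$ there is a pigeon
$a_C$ such that each placement in which $a_C$ is not homeless lies in
$W(\ell)$ for some literal $\ell$ of $C$.
\end{definition}

\begin{lemma}\label{lem:literal}
In a local model of order $N$ the following hold for each literal $\ell$.
\begin{enumerate}
\item The indicator of $W(\ell)$ is local.
\item If $\pi\in W(\ell)$, then $\Pr[\pi'\in W(\ell)]\ge1-2/N$.
\item For every $\pi$, with probability at least $1-2/N$ the neighbor $\pi'$
lies in exactly one of $W(\ell)$ and $W(\neg\ell)$.
\end{enumerate}
Moreover, every refutation uses more than $N$ axioms.
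\end{lemma}

\begin{proof}
The answer to a question about a pigeon shows whether it is homeless, which
gives the first claim. Let $a$ be the homeless pigeon of $\pi'$. With
probability at least $1-2/N$ the literal asks about neither pigeon $a$ nor
hole $\pi(a)$, and this gives the next two. Finally, if some pigeon is not
$a_C$ for any axiom $C$ that is used, then a placement in which it is homeless
satisfies all these axioms, which contradicts soundness.
\end{proof}

The formula $\PHP(K_{n+1,n})$ has a local model of order $n$. The variable
$x_{ah}$ asks for $\pi^{-1}(h)$ and is true if the answer is $a$.

\subsection{A local model of the grid}

We route each pigeon to its hole along an augmenting path. Bricks and dents
are taken from \cite{hphp}, and a related routing appears in \cite{dr}. Call a
node $(i,j)$ white if $i+j$ is even and black otherwise. A \emph{brick} is a
$6\times6$ subgrid, and a \emph{dent} is a node removed from its perimeter.

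\begin{lemma}\label{lem:brick}
Suppose that a brick has at most one dent on each side, at one of the two
middle nodes, and that it has equally many white and black dents. Then its
remaining nodes have a perfect matching.
\end{lemma}

\begin{proof}
The perimeter is a cycle, and the inner $4\times4$ square has a Hamiltonian
cycle. If the nodes removed from such a cycle alternate in color around it,
then the rest of the cycle can be matched. We are thus done unless the dents
are, in cyclic order, white, white, black, black. In that case take the
perimeter node that follows the first white dent and the one that follows the
first black dent. They are neither corners nor dents, and we match them to
their inner neighbors. Now the six nodes removed from the perimeter alternate
in color, and the two removed from the inner cycle have different colors.
\end{proof}

\begin{lemma}\label{lem:grid}
For odd $n$, the $\PHP$ on the $n\times n$ grid has a local model of order
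$N=\lfloor(n-7)/12\rfloor$.
\end{lemma}

\begin{proof}
For $0\le i\le2N$ and $1\le h\le N$, place a brick on grid rows
$6i+2,\dots,6i+7$ and grid columns $6h-4,\dots,6h+1$. We say that it is in
brick row $i$ and brick column $h$. Brick row $i$ has a \emph{terminal}, which
is the white node $(6i+5,1)$ if $i$ is even and the black node $(6i+4,1)$ if
$i$ is odd. Pigeon $a$ owns brick row $2a$, and hole $h\ge1$ owns brick row
$2h-1$ and brick column $h$.

All nodes outside the bricks and terminals get a fixed perfect matching. This
is possible because the terminals cut the first column into paths with an
even number of nodes, the rest of the first row has $n-1$ nodes, and what
remains is a union of disjoint $2\times2$ squares.

Given $\pi$, each pigeon $a$ with $h=\pi(a)\ne0$ gets a route. It starts at
the terminal of $a$, goes right to brick column $h$, follows this column to
brick row $2h-1$, and goes left to the terminal of $h$. Each time the route
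passes from one brick to the next, we put into the matching that one of the two
middle edges between them whose white end is in the brick being left. We also
match the two terminals of the route to their right neighbors.

No side of a brick is crossed by two routes. A route that visits a brick makes
a black dent where it enters and a white dent where it leaves. We complete the
matching inside each brick by Lemma~\ref{lem:brick}, in a way that depends
only on its dents. The result covers every node except the terminal of the
homeless pigeon, and it gives the values of the variables.

An edge across a horizontal side in brick column $h$ is determined by
$\pi^{-1}(h)$. An edge across a vertical side in brick row $2a$ is determined
by $\pi(a)$, and in an odd brick row such an edge is constant. An edge inside
a brick is determined by the at most two questions of its sides, and all other
edges are constant. Thus the edges at a node ask about no pigeon other than
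the owner, if any, of its brick row. The axioms of the node hold unless this
pigeon is homeless.
\end{proof}

\begin{remark}
The same assignment is a local model of the Tseitin formula on the odd grid
with all charges odd. Our lower bounds therefore hold for that formula as
well, which sharpens the bound of \cite{hr}.
\end{remark}

\section{The two-step lemma}\label{sec:two}

The purpose of this section is to prove the following lemma.

\begin{lemma}\label{lem:two}
For every $\varepsilon\in(0,1)$ there is a $K$ such that the following holds.
Let $M\ge\max(N,2^d)$. Let $\mathbf C$ be a random local formula that always
has an OR gate on top, depth at most $d$ and size at most $M$, and put
$\alpha(\pi)=\Pr[\mathbf C(\pi)=1]$. Then the fraction of placements with
$|P^2\alpha(\pi)-P\alpha(\pi)|>\varepsilon$ is at most
\[ K\exp\Bigl(-\frac{N}{K^d\lambda(d,M)}\Bigr). \]
\end{lemma}

We first work on the cube $\{0,1\}^m$, where we show that small formulas are
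very unlikely to predict many bits from the other bits. Results of this kind
were proved for decision trees and certificates by Meir and Wigderson
\cite{mw} and by Smal and Talebanfard \cite{st}, and for small-depth circuits
by Viola \cite{viola}. We need a version with the optimal dependence on size
and depth.

\subsection{Predicting bits}

For $y\in\{0,1\}^m$ and $J\subseteq[m]$, say that a function \emph{survives
$J$ at $y$} if it equals $1$ on all points that agree with $y$ outside $J$. A
\emph{$p$-random} set contains each element independently with probability
$p$.

\begin{lemma}\label{lem:survive}
For every $\gamma\in(0,1)$ there is a $K_1$ such that the following holds. Let
$M\ge2^d$, let $1\le t\le M$ be an integer, and let
$p=1/(K_1^d\lambda(d,M))$. Let $\mathcal G$ be a set of at most $M^2$
$2$-formulas of size at most $M$, each of which is a leaf or has an AND gate
on top and depth at most $d-1$. Then for all but a fraction $4M^{-t}$ of the
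points $y$, any $t$ members of $\mathcal G$ that are true at $y$ all survive a
$p$-random set at $y$ with probability at least $\frac12e^{-\gamma t}$.
\end{lemma}

\begin{proof}
If $d=1$, all members are leaves and the probability is at least
$(1-p)^{2t}\ge e^{-\gamma t}$. Let $d\ge2$. A conjunction of $t$ members has
depth at most $d-1$ and size at most $M^2$, and there are at most $M^{2t}$ such
conjunctions. Use Lemma~\ref{lem:crit} with
$q=1/(A_1^{d-1}\lambda(d-1,M^2))$ and $s=\lceil5t\log M\rceil\le6t\log M$.
Except with probability $M^{2t}\cdot2M^2\cdot M^{-5t}\le2M^{-t}$, all the
conjunctions get decision trees of depth at most $2s$.

Generate the restriction from a uniform $y$ and a $q$-random set $\Lambda$ of
free variables. By Markov's inequality, for all but a fraction $4M^{-t}$ of the
$y$ the trees exist with probability at least $\frac12$ over $\Lambda$. Obtain
the $p$-random set $J$ by keeping each element of $\Lambda$ with probability
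$p/q$. By (\ref{eq:lambda}) we have $p/q\le\gamma/(24\log M)$ if $K_1$ is
large. A conjunction that is true at $y$ survives if $J$ avoids the variables
that its tree reads on input $y$. This has probability at least
$(1-p/q)^{2s}\ge e^{-4sp/q}\ge e^{-\gamma t}$.
\end{proof}

\begin{lemma}\label{lem:predict}
For every $\eta\in(0,1)$ there is a $K_2$ such that the following holds. Let
$M\ge\max(m,2^d)$. Let $f_1,\dots,f_m$ be $2$-formulas with an OR gate on top,
depth at most $d$ and size at most $M$, such that $f_j$ does not depend on
$y_j$. Then, for uniform $y\in\{0,1\}^m$,
\[ \Pr\Bigl[\Bigl|\sum_{j=1}^m(-1)^{y_j}f_j(y)\Bigr|\ge\eta m\Bigr]
\le K_2\exp\Bigl(-\frac{m}{K_2^d\lambda(d,M)}\Bigr). \]
\end{lemma}

\begin{proof}
We bound the probability that the sum is at least $\eta m$. The other tail is
the same with all signs reversed. Merge adjacent OR gates and let $\mathcal G$
be the set of inputs to the top gates of the $f_j$. Put $\gamma=\eta^2/400$,
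take $p$ from Lemma~\ref{lem:survive}, and let $t=\lfloor pm\rfloor$. We may
assume that $pm$ exceeds any given constant depending on $\eta$, since
otherwise the bound is trivial for large $K_2$.

Let $J$ be $p$-random and define
\[ Y=\sum_{j\in J}(-1)^{y_j}f_j(y),\qquad
Z=\sum_{j\in J}(-1)^{y_j}\,\mathbf 1[f_j\text{ survives $J$ at $y$}]. \]
Let $0\le z\le1$, and recall that $e^x\le1+x+x^2$ for $|x|\le1$. Given $J$ and
the bits of $y$ outside $J$, the variable $Z$ is a sum of at most $|J|$
independent uniform signs. Hence
$\E e^{zZ}\le\E(1+z^2)^{|J|}\le e^{z^2pm}$, and $z=\eta/8$ gives
\begin{equation}\label{eq:Z}
\Pr_{y,J}[Z\ge\eta pm/4]\le e^{-\eta^2pm/64}.
\end{equation}

Now fix a point $y$ at which the sum in the lemma is at least $\eta m$ and
which is not exceptional in Lemma~\ref{lem:survive}. We have
$\E_Je^{-zY}\le e^{-z\eta pm+z^2pm}$, and $z=\eta/4$ gives
\begin{equation}\label{eq:Y}
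\Pr_J[Y<\eta pm/2]\le e^{-\eta^2pm/16}.
\end{equation}
We look for a not too unlikely event $\mathcal E$ on which $Z$ is close to
$Y$.

Start with $T=\emptyset$, and always let $\mathcal E$ be the event that all
members of $T$ survive $J$ at $y$. As long as some $g\in\mathcal G$ with
$g(y)=1$ has $\Pr[g\text{ survives}\mid\mathcal E]<e^{-2\gamma}$, add it to
$T$. If $T$ reached size $t$, we would have
$\Pr[\mathcal E]<e^{-2\gamma t}\le\frac12e^{-\gamma t}$, contrary to
Lemma~\ref{lem:survive}. Thus the process stops earlier, and by the same
lemma, with repetitions among the $t$ members,
\[ \Pr[\mathcal E]\ge\tfrac12e^{-\gamma t}\ge e^{-\eta^2pm/200}. \]
If $f_j(y)=1$, then some input to its top gate is true at $y$. Since the
process has stopped, $f_j$ then fails to survive with probability at most
$2\gamma$, given $\mathcal E$.

Whether $f_j$ survives depends only on $J\setminus\{j\}$. The event
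$\mathcal E$ is preserved when elements are removed from $J$, so conditioned on
$\mathcal E$ and on any value of $J\setminus\{j\}$, the probability that
$j\in J$ is at most $p$. It follows that
\[ \E\bigl[\,|Y-Z|\bigm|\mathcal E\,\bigr]\le
\sum_{j:f_j(y)=1}\Pr[j\in J\text{ and $f_j$ does not survive}\mid\mathcal E]
\le2\gamma pm. \]
Given $\mathcal E$, we therefore have $|Y-Z|\le8\gamma pm\le\eta pm/4$ with
probability at least $\frac34$. By (\ref{eq:Y}) we also have $Y\ge\eta pm/2$
with conditional probability at least $\frac34$. Hence
\[ \Pr_J[Z\ge\eta pm/4]\ge\tfrac12e^{-\eta^2pm/200}. \]
By (\ref{eq:Z}), the fraction of such points $y$ is at most
$2e^{-\eta^2pm/100}$. The exceptional points add $4M^{-t}\le8\cdot2^{-pm}$,
and the lemma follows from the choice of $p$.
\end{proof}

\subsection{From the cube to placements}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
We may assume $N\ge3/\varepsilon$. It is enough to prove the bound among the
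placements with a given homeless pigeon $v$. For distinct $v,a,b$ we have
\[ (v\,a)\circ(a\,b)=(a\,b)\circ(v\,b). \]
Two steps lead back to $\pi$ with probability $1/N$, and otherwise to
$\pi\circ(v\,a)\circ(a\,b)$ for a uniform pair of distinct pigeons
$a,b\ne v$. Hence $P^2\alpha(\pi)-P\alpha(\pi)$ is within $1/N$ of
\[ \Delta(\pi)=\E_{a,b,\mathbf C}\bigl[\mathbf C(\pi\circ(a\,b)\circ(v\,b))
-\mathbf C(\pi\circ(v\,b))\bigr]. \]

Let $m=\lfloor N/2\rfloor$. Let $\omega$ consist of an outcome $C$ of
$\mathbf C$ and, independently, $m$ uniformly random disjoint pairs
$(a_j,b_j)$ of pigeons other than $v$. Then $\Delta=\E_\omega\Delta_\omega$,
where
\[ \Delta_\omega(\pi)=\frac1m\sum_{j=1}^m
\bigl(C(\pi\circ(a_j\,b_j)\circ(v\,b_j))-C(\pi\circ(v\,b_j))\bigr). \]
Fix $\omega$. The placements with $v$ homeless are partitioned into cubes
$\pi_y=\pi_0\circ\prod_j(a_j\,b_j)^{y_j}$, $y\in\{0,1\}^m$. On one cube, the
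answer to a question depends on at most one bit of $y$. Thus
$g_j(y)=C(\pi_y\circ(v\,b_j))$ is a $2$-formula with the same gates as $C$.
Let $g_j^0$ and $g_j^1$ be obtained from it by setting $y_j$ to $0$ and $1$.
Then
\[ \Delta_\omega(\pi_y)=\frac1m\sum_{j=1}^m(-1)^{y_j}
\bigl(g_j^1(y)-g_j^0(y)\bigr). \]
Two applications of Lemma~\ref{lem:predict} with $\eta=\varepsilon/6$ show
that $|\Delta_\omega|\ge\varepsilon/3$ on at most a fraction
$\delta=2K_2\exp(-m/(K_2^d\lambda(d,M)))$ of the placements.

If $|P^2\alpha(\pi)-P\alpha(\pi)|>\varepsilon$, then
$|\Delta(\pi)|>2\varepsilon/3$. As $|\Delta_\omega|\le1$, this implies
$\Pr_\omega[|\Delta_\omega(\pi)|\ge\varepsilon/3]\ge\varepsilon/3$. The
fraction of such $\pi$ is therefore at most $3\delta/\varepsilon$.
\end{proof}

\section{Evaluating a proof}\label{sec:eval}

All our lower bounds follow from one statement.

\begin{lemma}\label{lem:main}
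For every Frege system there is a $K$ such that the following holds. Let
$M\ge\max(N,2^d)$. Suppose that a CNF with a local model of order $N$ has a
refutation of depth at most $d$, with at most $S$ distinct subformulas and
with lines of weight at most $M$. Then
\[ S\ge K^{-d}\exp\Bigl(\frac{N}{K^d\lambda(d,M)}\Bigr). \]
\end{lemma}

Let $\kappa\ge1$ bound the total number of subformulas in any rule scheme, and
put
\[ u=100\kappa,\qquad\theta=1/u,\qquad\varepsilon=\theta^5 . \]
We may assume $N\ge u$, as otherwise the lemma is trivial for large $K$.

\subsection{Where a formula is true}

To each reduced formula $F$ we assign a set $W(F)$ of placements, at which we
regard it as true, and a subset $W^+(F)$, at which it is true with a margin.
To each disjunction $F$ we also assign a random local formula $\mathbf C_F$.
Let $\mathbf C_F'$ be the random formula
$\pi\mapsto\mathbf C_F((0\,h)\circ\pi)$, where $h\ne0$ is an independent
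uniform hole. We write
\[ \alpha_F(\pi)=\Pr[\mathbf C_F(\pi)=1],\qquad
\phi_F(\pi)=P\alpha_F(\pi)=\Pr[\mathbf C'_F(\pi)=1]. \]
The definition is by induction on depth.
\begin{itemize}
\item For a literal, $W^+(\ell)=W(\ell)$ is the set in
Definition~\ref{def:model}.
\item For a disjunction $F$, the sets $W(F)$ and $W^+(F)$ are the unions of
the corresponding sets of its disjuncts.
\item For a disjunction $F$, the formula $\mathbf C_F$ is an OR gate. For each
literal $\ell\in\dis(F)$ it has the indicator of $W(\ell)$ as an input. For
each other disjunct $\neg G$ it has $2^k$ \emph{trials} as inputs, where
$k=\lceil\log(\|F\|/(\varepsilon\|G\|))\rceil$. A trial is the AND of $uk$
copies of $\neg\mathbf C'_G$, and all copies are independent.
\item For a disjunction $F$,
\[ W(\neg F)=\{\pi:\phi_F(\pi)\le2\theta\},\qquad
W^+(\neg F)=\{\pi:\phi_F(\pi)\le\theta/4\}. \]
\end{itemize}
The trials are the usual way to amplify a gap in small depth, as in Ajtai and
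Ben-Or \cite{ab}. A formula that is not reduced gets the sets of its reduced
form. Then, for all formulas,
\begin{equation}\label{eq:or}
W(F\lor G)=W(F)\cup W(G).
\end{equation}
Also, $W(0)$ is empty and $W(\neg0)$ contains every placement.

\begin{lemma}\label{lem:formula}
Let $F$ be a reduced disjunction of depth $j$. Then $\mathbf C_F$ is a local
formula with an OR gate on top, depth at most $j$ and size at most
$(4u/\varepsilon^2)^j\|F\|^3$. We have $\alpha_F\ge1-\varepsilon$ on $W^+(F)$
and $\alpha_F\le\varepsilon$ outside $W(F)$.
\end{lemma}

\begin{proof}
Push negations to the leaves. By induction $\neg\mathbf C_G'$ has an AND gate
on top and depth at most $j-1$, and after merging gates so does a trial. The
number of copies of $\mathbf C_G'$ is
$uk2^k\le u4^k\le(4u/\varepsilon^2)\|F\|^2/\|G\|^2$. Hence a disjunct $D$
contributes at most $(4u/\varepsilon^2)^j\|F\|^2\|D\|$ leaves, and we sum over
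$D$.

A trial for $\neg G$ succeeds with probability $(1-\phi_G(\pi))^{uk}$. If
$\pi\notin W(\neg G)$, this is at most $e^{-2k}\le4^{-k}$, so some trial
succeeds with probability at most $2^{-k}\le\varepsilon\|G\|/\|F\|$. Summing
over the disjuncts gives the bound outside $W(F)$. If $\pi\in W^+(\neg G)$, a
trial succeeds with probability at least $(3/4)^k$, so all trials fail with
probability at most $\exp(-(3/2)^k)\le2^{-k}\le\varepsilon$. If
$\pi\in W(\ell)$ for a literal $\ell\in\dis(F)$, then $\alpha_F(\pi)=1$.
\end{proof}

\subsection{Negation}

Let $\Gamma$ be the set of reduced forms of the disjunctions that occur as
subformulas in the refutation. We have $|\Gamma|\le S$, and every disjunction
occurring in a member of $\Gamma$ is in $\Gamma$. Put $\chi_F=1-\phi_F$. Let
$B_0$ be the set of placements at which, for some $F\in\Gamma$,
\[ |P\phi_F-\phi_F|>\varepsilon\qquad\text{or}\qquad
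|P^2(\chi_F^2)-P(\chi_F^2)|>\varepsilon . \]
Let $B_{i+1}$ consist of $B_i$ and all $\pi$ with
$\Pr[\pi'\in B_i]>\varepsilon$.

\begin{lemma}\label{lem:bad}
There is a $K_3$, depending only on $\kappa$, such that the fraction of
placements in $B_{2d}$ is at most $SK_3^d\exp(-N/(K_3^d\lambda(d,M)))$.
\end{lemma}

\begin{proof}
We have $P\phi_F-\phi_F=P^2\alpha_F-P\alpha_F$, and $1-\chi_F^2$ is the
acceptance probability of the OR of two independent copies of $\mathbf C_F'$.
By Lemma~\ref{lem:formula} and $2^d\le M$, both this formula and
$\mathbf C_F$ have an OR gate on top, depth at most $d$ and size $M^{O(1)}$.
Lemma~\ref{lem:two}, (\ref{eq:lambda}) and a union bound over $\Gamma$ give a
bound of the stated form for $B_0$. Since the graph is regular, Markov's
inequality gives $|B_{i+1}|\le(1+1/\varepsilon)|B_i|$.
\end{proof}

The next lemma is the center of the argument. Its second part says that
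$\phi_F$ is rarely far from both $0$ and $1$. This is what keeps errors from
accumulating with the depth.

\begin{lemma}\label{lem:neg}
Let $F\in\Gamma$ have depth at most $j$.
\begin{enumerate}
\item[(a)] If $\pi\in W(F)\setminus B_{2j-2}$, then
$\phi_F(\pi)\ge1-8\theta$.
\item[(b)] If $\pi\notin B_{2j}$, then
$\Pr[\theta/4<\phi_F(\pi')<1-9\theta]\le\theta$.
\item[(c)] If $\pi\in W(\neg F)\setminus B_{2j}$, then
$\Pr[\pi'\in W^+(\neg F)]\ge1-7\theta$.
\item[(d)] If $\pi\notin B_{2j}$, then with probability at least $1-11\theta$
the neighbor $\pi'$ lies in exactly one of $W(F)$ and $W(\neg F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j\ge1$, and write $\phi,\chi$ for $\phi_F,\chi_F$.

(a) We have $\pi\in W(D)$ for some disjunct $D$, and then $\pi'\in W^+(D)$
with probability at least $1-7\theta$. For a literal this follows from
Lemma~\ref{lem:literal}, and otherwise from (c) for depth $j-1$. By
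Lemma~\ref{lem:formula},
$\phi(\pi)=\E\alpha_F(\pi')\ge1-7\theta-\varepsilon$.

(b) Expanding the square gives
\[ \E\bigl(\chi(\pi')-\chi(\pi'')\bigr)^2=
\bigl(P^2(\chi^2)-P(\chi^2)\bigr)(\pi)
+2\E\bigl[\chi(\pi')\,(\chi-P\chi)(\pi')\bigr]. \]
The first term is at most $\varepsilon$ since $\pi\notin B_0$. The function
$|\chi-P\chi|$ is at most $\varepsilon$ outside $B_0$ and at most $1$
everywhere. As $\pi\notin B_1$, the second term is at most $4\varepsilon$.
Hence $|\phi(\pi')-\phi(\pi'')|\ge\theta$ has probability at most
$5\varepsilon/\theta^2$. Also $\Pr[\pi''\in B_{2j-2}]\le2\varepsilon$.

Let $\beta$ be the probability in (b). Whenever $\phi(\pi')>\theta/4$,
Lemma~\ref{lem:formula} gives
$\Pr[\pi''\in W(F)\mid\pi']\ge\theta/4-\varepsilon\ge\theta/8$. If
$\pi''\in W(F)$ and $\phi(\pi')<1-9\theta$, then by (a) either
$\pi''\in B_{2j-2}$ or $\phi(\pi'')-\phi(\pi')\ge\theta$. Therefore
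\[ \beta\theta/8\le2\varepsilon+5\varepsilon/\theta^2\le7\theta^3, \]
and $\beta\le56\theta^2\le\theta$.

(c) Since $\pi\notin B_0$, we have
$\E\phi(\pi')\le\phi(\pi)+\varepsilon\le3\theta$. Thus
$\phi(\pi')\ge1-9\theta$ has probability at most $6\theta$, and by (b)
$\phi(\pi')>\theta/4$ has probability at most $7\theta$.

(d) By (a), a placement in both sets lies in $B_{2j-2}$, so $\pi'$ is in both
with probability at most $\varepsilon$. Using in turn
Lemma~\ref{lem:formula}, the fact that $\pi\notin B_0$, and (b), we get
\begin{align*}
\Pr[\pi'\in W(F)]&\ge\phi(\pi)-\varepsilon\ge\E\phi(\pi')-2\varepsilon\\
&\ge\Pr[\phi(\pi')\ge1-9\theta]-9\theta-2\varepsilon
\ge\Pr[\pi'\notin W(\neg F)]-10\theta-2\varepsilon .
\end{align*}
So $\pi'$ is in neither set with probability at most $10\theta+3\varepsilon$,
and $10\theta+4\varepsilon\le11\theta$.
\end{proof}

\subsection{Soundness}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
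By Lemma~\ref{lem:bad} it is enough to show that $B_{2d}$ contains more than a
quarter of all placements. Suppose that it does not, and let $X$ be the number
of placements. Deleting $B_{2d}$ from the graph leaves at least $NX/4$ of the
$NX/2$ edges. Keep deleting placements of degree less than $N/4$. This removes
fewer than $NX/4$ edges. We are left with a nonempty set $U$, disjoint from
$B_{2d}$, such that $\Pr[\pi'\in U]\ge1/4$ for all $\pi\in U$.

Say that a placement \emph{decides} $F$ if it lies in exactly one of $W(F)$
and $W(\neg F)$. Let $F$ be a subformula of the refutation and let $\pi\in U$.
By Lemmas~\ref{lem:literal} and~\ref{lem:neg}(d), $\pi'$ decides $F$ with
probability at least $1-11\theta$. If $\pi\in W(\neg F)$, then
$\pi'\in W(\neg F)$ with probability at least $1-7\theta$. To see this, apply
Lemma~\ref{lem:literal} or Lemma~\ref{lem:neg}(c) to a disjunct $D$ of the
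reduced form of $\neg F$ with $\pi\in W(D)$.

Take the first line $L$ for which $W(\neg L)$ meets $U$. There is one, since
the last line is $0$. Let $\pi\in U\cap W(\neg L)$.

Suppose that $L$ is an axiom. Since $7\theta+11\theta+1/N<1/4$, some neighbor
of $\pi$ lies in $W(\neg L)$, decides $L$, and does not have $a_L$ homeless.
By Definition~\ref{def:model} it also lies in $W(L)$, a contradiction.

Otherwise $L$ is derived by an instance of a rule. The subformulas of the
scheme give at most $\kappa$ subformulas of the refutation. Since
$7\theta+11\kappa\theta<1/4$, some neighbor $\sigma\in U\cap W(\neg L)$ decides
all of them. Give such a formula $F$ the value $1$ if $\sigma\in W(F)$ and the
value $0$ otherwise. These values respect $\lor$ by (\ref{eq:or}), they respect
$\neg$ by the choice of $\sigma$, and the constant $0$ gets the value $0$. The
conclusion $L$ has the value $0$ and the rule is sound, so some premise $L'$
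has the value $0$. Then $\sigma\in U\cap W(\neg L')$, which contradicts the
choice of $L$.
\end{proof}

\section{The lower bound for proof size}\label{sec:size}

\begin{theorem}\label{thm:size}
For every Frege system there is a $c>0$ such that, for $1\le d\le\log n$,
every depth-$d$ refutation of $\PHP_n$ has size at least $2^{cdn^{1/d}}$.
\end{theorem}

\begin{proof}
By Section~\ref{sec:walk}, $\PHP_n$ has a local model of order $N$ with
$\Omega(n)\le N\le n$. Let $S$ be the size of the refutation and put
$M=\max(S,n)$. By Lemma~\ref{lem:literal} we have $S>N$, so
$\log M=O(\log S)$. Take logarithms in Lemma~\ref{lem:main} and use
$d\le\log M$. This gives
\[ d\Bigl(\frac{\log M}{d}\Bigr)^d=\lambda(d,M)\log M\ge2^{-O(d)}n . \]
Taking $d$th roots we get $\log M=\Omega(dn^{1/d})$.
\end{proof}

\section{The lower bounds for number of lines}\label{sec:lines}

\begin{theorem}\label{thm:short}
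For every Frege system there is a $K$ such that, for $1\le d\le\log n$ and
$M\ge n$, every depth-$d$ refutation of $\PHP_n$ with lines of size at most
$M$ has at least
\[ M^{-K}\exp\Bigl(\frac{n}{K^d(\frac1d\log M)^{d-1}}\Bigr) \]
lines.
\end{theorem}

\begin{proof}
A refutation with $T$ lines has at most $TM$ subformulas. Apply
Lemma~\ref{lem:main}, and use $N=\Omega(n)$ and $2^d\le M$.
\end{proof}

When the lines may have any size, we use the standard relation between lines
and distinct subformulas (see \cite{kbook}).

\begin{theorem}\label{thm:lines}
For every Frege system there is a $c>0$ such that, for $1\le d\le\log n$,
every depth-$d$ refutation of $\PHP_n$ has at least $2^{c(n^{1/d}+\log n)}$
lines.
\end{theorem}

\begin{proof}
Let $T$ be the number of lines, so that $T>N=\Omega(n)$. Call a formula active
if it is $0$, a subformula of an axiom, or the instance of a subformula of the
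scheme in one of the inferences. Define a map $\Phi$ that sends inactive
formulas to $0$, fixes $0$ and the variables, and commutes with the top
connective of an active formula. It fixes the axioms, maps each inference to an
instance of the same rule, and does not increase depth. The image of the
refutation is thus a refutation with at most $S=\kappa T+n^{O(1)}$ distinct
subformulas, where we take $S\ge n$.

Each reduced disjunction now has at most $S$ disjuncts, so all weights are at
most $M=S^d$. We have $\lambda(d,M)=(\log S)^{d-1}$, and
Lemma~\ref{lem:main} gives $(\log S)^d\ge2^{-O(d)}n$. Since
$\log S=O(\log T)$, the theorem follows.
\end{proof}

\section{Matching upper bounds}\label{sec:upper}

We sweep through the graph and keep track of a parity. This is the usual
approach to such formulas, see for instance \cite{girs}. The only care needed
is not to waste a level of depth.

\begin{lemma}\label{lem:upper}
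For $1\le d\le\log n$ and any integer $t\ge2$, the formula $\PHP_n$ has a
refutation in $\mathcal F_0$ of depth at most $d$ with
$n^{O(1)}2^{O(t+n/t^{d-1})}$ lines, each of size $n^{O(1)}2^{O(dt)}$.
\end{lemma}

\begin{proof}
We treat a line as its set of disjuncts. Reordering, rebracketing and removing
repetitions take a number of steps polynomial in the number of disjuncts, and
do not increase the depth. A disjunct $0$ can be added and removed at will.
Write $\overline D$ for the reduced form of $\neg D$. Suppose that we have
$C\lor\overline D$ for all $D\in\dis(F)$. Then cuts derive $C$ from $C\lor F$.
If $F$ has depth at most $d-1$, the negation rules also derive $C\lor\neg F$
within depth $d$.

For a literal $H$, say that \emph{$F$ yields $F'$ under $H$} if we have derived
$\overline H\lor\overline D\lor F'$ for all $D\in\dis(F)$. Write
$F\equiv_HF'$ if each of the two yields the other. Bits are added modulo two.

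\paragraph{The sweep.}
We use at most $n+1$ one-bit registers. A \emph{description} gives two clauses
$Q_h(0),Q_h(1)$ for each register $h$, where $Q_h(b)$ is read as ``register $h$
is not $b$''. The \emph{blank} description has $Q_h(0)=0$ and $Q_h(1)=\neg0$.
A \emph{step of parity $e$} from $Q$ to $Q'$ consists of a clause, which is an
axiom or $\neg0$, and for each literal $H$ of this clause a vector $\delta$ of
parity $e$ such that
\begin{equation}\label{eq:step}
Q_h(b)\equiv_HQ'_h(b+\delta_h)\qquad\text{for all $h$ and $b$.}
\end{equation}
We give $O(n^2)$ steps of odd total parity that lead from the blank description
back to itself. Each line required by (\ref{eq:step}) will be a weakening of an
axiom or of a logical axiom.

For $K_{n+1,n}$, with pigeons $0,\dots,n$, the registers are the holes. For
$0\le i\le n+1$ let $Q^i_h(0)=\bigvee_{a<i}x_{ah}$ and
$Q^i_h(1)=\bigvee_{a\ge i}x_{ah}$, where an empty disjunction is $0$. The step
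from $Q^i$ to $Q^{i+1}$ uses the axiom $\bigvee_hx_{ih}$, and for $H=x_{ih}$
the vector $\delta$ has its only $1$ at $h$. By the axioms $\bigvee_ax_{ah}$,
the clause $\neg0$ gives a step from the blank description to $Q^0$ with
$\delta=0^n$, and a step from $Q^{n+1}$ to the blank description with
$\delta=1^n$. The total parity is that of $2n+1$.

For the grid there is one register for each column and one more. A register
holds an edge $f$, in the sense that $Q(0)=x_f$ and $Q(1)=\neg x_f$, where
$x_f$ is the constant $0$ if $f$ leaves the grid. We visit the nodes row by row
from left to right, with one step for each node $v$. In this step the register
of its column changes from the edge above $v$ to the edge below $v$, and the
extra register changes from the edge to the left of $v$ to the edge to its
right. The step uses the axiom $\bigvee_{f\ni v}x_f$. For $H=x_f$, the vector
$\delta$ has its only $1$ at the register that holds $f$ before or after the
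step. The total parity is that of $n^2$.

\paragraph{The formulas.}
Make the registers the leaves of a tree, all at distance $d$ from the root $r$.
The root has at most $\lceil(n+1)/t^{d-1}\rceil$ children and every other inner
node has at most $t$. Let $w$ be an inner node, and let $c$ range over the bit
vectors indexed by its children $z$. Given a description, define
\[ R_w(c)=0\lor\bigvee_zQ_z(c_z),\qquad\text{and for $w\ne r$,}\qquad
Q_w(b)=\bigvee_{c:\ \sum_zc_z\ne b}\neg R_w(c). \]
If $w$ has height $k$, then $R_w(c)$ has depth at most $k$ and $Q_w(b)$ has
depth at most $k+1$. Thus all these formulas have depth at most $d$, and
$R_w(c)$ has depth at most $d-1$ for $w\ne r$. Say that a description
\emph{has parity $b$} if we have derived $R_r(c)$ for all $c$ of parity
different from $b$.

\paragraph{One step.}
Fix $H$ and $\delta$. Let $\delta_w$ be the sum of $\delta$ over the registers
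below $w$, and let $c+\delta$ have the coordinates $c_z+\delta_z$. We derive
\[ R_w(c)\equiv_HR_w'(c+\delta)\qquad\text{and}\qquad
Q_w(b)\equiv_HQ_w'(b+\delta_w) \]
by induction on the height. The first relation follows by weakening from the
second one for the children. For the second, consider a disjunct
$\neg R_w(c)$ of $Q_w(b)$. Since $R'_w(c+\delta)$ yields $R_w(c)$, the negation
rules give $\overline H\lor R_w(c)\lor\neg R'_w(c+\delta)$. The last formula is
a disjunct of $Q'_w(b+\delta_w)$, so weakening gives the required line. The
converse direction is symmetric.

Suppose that $Q$ has parity $b$ and that the step has parity $e$. Let $c'$ have
parity different from $b+e$. For each $H$ we have already derived
$R_r(c'+\delta)$, and cuts give $\overline H\lor R'_r(c')$. Cutting these lines
against the clause of the step gives $R_r'(c')$. Hence $Q'$ has parity $b+e$.

\paragraph{The two ends.}
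For the blank description we derive, by induction on the height, the line
$Q_w(1)$ and the lines $\overline D$ for $D\in\dis(Q_w(0))$. At the leaves
these are all $\neg0$. Given them for the children of $w$, we get $R_w(c)$ for
all $c\ne0$ by weakening, and we have $\overline D$ for all
$D\in\dis(R_w(0))$. For $w\ne r$ the latter lines give $\neg R_w(0)$, which
completes the induction.

In particular the blank description has parity $0$. After the sweep it also has
parity $1$, so we have derived $R_r(0)$. Cutting away its disjuncts gives $0$.

There are $n^{O(1)}$ choices of a step, a literal $H$ and a node $w$, and for
each of them there are $2^{O(t+n/t^{d-1})}$ vectors $c$. Every line has
$n^{O(1)}2^t$ disjuncts. The size of the formulas grows by a factor $O(t2^t)$
at each level below the root. This gives the stated bounds.
\end{proof}

\begin{theorem}\label{thm:upper}
There is a constant $K$ such that the following hold for $1\le d\le\log n$.
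\begin{enumerate}
\item $\PHP_n$ has a depth-$d$ refutation in $\mathcal F_0$ of size at most
$2^{Kdn^{1/d}}$ with at most $2^{K(n^{1/d}+\log n)}$ lines.
\item For $M\ge n^K$, it has a depth-$d$ refutation in $\mathcal F_0$ with at
most $M\exp(K^dn/\lambda(d,M))$ lines, each of size at most $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part use Lemma~\ref{lem:upper} with $t=\lceil n^{1/d}\rceil$, and
note that $\ln n\le dn^{1/d}$. For the second use
$t=\lfloor\log M/(K'd)\rfloor$ for a large constant $K'$. If $K$ is large
compared to $K'$, then $t\ge2$ and the bound $n^{O(1)}2^{O(dt)}$ is at most
$M$.
\end{proof}

\section{Final words}\label{sec:final}

The constant factor in the exponent is not determined by our arguments. The
upper bounds count modulo two, and for this they need the functional and onto
axioms. Without these axioms the lower bounds still hold, but we do not prove
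that they are tight.

The grid formula has about $n^2$ variables and a local model of order about
$n$. It is natural to ask whether the $\PHP$ on some graph of bounded degree
with $O(n)$ nodes also needs size $2^{\Omega(dn^{1/d})}$. On such a graph,
moving the homeless pigeon to a random place changes at least logarithmically
many variables, so a different walk seems to be needed.

\end{document}
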